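\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm,enumitem,fullpage,hyperref}

\newtheorem{Thm}{Theorem}[section]
\newtheorem{Lemma}[Thm]{Lemma}
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Cor}[Thm]{Corollary}
\theoremstyle{definition}
\newtheorem{Def}[Thm]{Definition}
\newtheorem{Rem}[Thm]{Remark}

\newcommand{\ft}{\mathfrak{t}}
\newcommand{\fc}{\mathfrak{c}}
\newcommand{\fz}{\mathfrak{z}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\abs}[1]{\lvert#1\rvert}
\DeclareMathOperator{\val}{val}
\DeclareMathOperator{\codim}{codim}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}

\begin{document}
\title{Tame tori and $\delta$-regularity of the Hitchin fibration\\ in positive characteristic}
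\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $G$ be a reductive group and $X$ a smooth projective curve of genus $g$ over an algebraically closed field of characteristic $p$. We prove that the Hitchin fibration twisted by a line bundle of degree at least $2g$ is $\delta$-regular whenever $p$ exceeds the Coxeter number of $G$. The canonical bundle and line bundles of degree $2g-1$ are treated under a larger explicit bound that depends only on $G$. We then determine the generic singularities along the strata for which the codimension estimate is an equality.
\end{abstract}

{\renewcommand{\thefootnote}{}
\footnotetext{MSC2020: Primary 14H60, 14D20; Secondary 14G17, 20G25, 22E57}
\footnotetext{Keywords: Hitchin fibration, $\delta$-regularity, Severi inequality, tamely ramified tori, good semisimple elements}}

\tableofcontents

\section{Introduction}

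Ng\^o's support theorem, the geometric core of his proof of the fundamental lemma (\cite{Ngo10}), recovers the cohomology of singular Hitchin fibers from that of smooth ones. It depends on an estimate called \textit{$\delta$-regularity}: the points of the Hitchin base with $\delta$-invariant equal to $\delta$ should form a set of codimension at least $\delta$. In characteristic zero this follows from a tangent space computation and generic smoothness, see \cite{Ngo11, dCFFM}, and \cite{DH} for plane curves. In positive characteristic, where the fibration is used to count orbital integrals, the estimate was left open in \cite[\S5.7]{Ngo10}. It is shown there, using the work of Goresky, Kottwitz and MacPherson (\cite{GKM}), that the estimate holds for a fixed $\delta$ once the degree of the twisting line bundle is large in terms of $\delta$. Since the range of $\delta$ grows with the degree, this does not cover the whole base. Restrictions of this kind are still imposed in recent work, see for example \cite[Corollary~8.12]{HL}, and the estimate is among the characteristic zero inputs to the support theorems of \cite{CL} and \cite{dC}. In this paper we prove $\delta$-regularity on the whole base under an explicit condition on the characteristic that involves only the group.

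To state the results, let $G$ be almost simple of rank $r$, with Weyl group $W$ and Coxeter number $h$. The passage to reductive groups is made in Corollary \ref{Cor-reductive}. Let $X$ be a curve of genus $g$ over an algebraically closed field of characteristic $p$, let $L$ be a line bundle of degree $d>0$ on $X$, and let $\cA^\heartsuit$ be the generically regular semisimple part of the Hitchin base. In Theorem \ref{Thm-main} we show that
\[ \codim Z \geq \delta(Z) \qquad \text{for every closed irreducible } Z \subset \cA^\heartsuit \]
if $p>h$ and $d \geq 2g$. This includes the range $p>2h$ in which the fundamental lemma is stated in \cite{Ngo10}. If $p>(2r-1)h$, then the same inequality holds for $d=2g-1$, and also for the canonical bundle on the anisotropic locus. For $d \geq (1+h/2)g$ we can allow every prime $p \nmid \abs{W}$, except $p=5$ for $F_4$ and $p=11,13$ for $E_8$ (Corollary \ref{Cor-all-primes}). In Theorem \ref{Thm-nodes} we show that for $p>h$ and $d>2g$ the strata of codimension exactly $\delta$ generically have the mildest possible singularities. As an application, the support theorem for the stable part of the cohomology holds over the entire anisotropic locus (Corollary \ref{Cor-support}).

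For $\GL_n$ we obtain the Severi inequality for spectral curves when $p>n$. If $X$ is the projective line, this inequality is a case of a theorem of Tyomkin (\cite{Tyomkin}) on toric surfaces, which holds in every characteristic; see also \cite{CHT}. His proof is tropical and uses the toric structure.

The difficulty in characteristic $p$ can be seen in the family $y^2=(u-\xi)^p$. The singular point moves with $\xi$, but the derivative of the equation with respect to $\xi$ is zero, so the tangent space of the base does not see the motion. To control such points we use the fact that, for $p \nmid \abs{W}$, every torus is tame (\cite{Fintzen}). In Section \ref{section-good} we apply this over a residue field that is separably closed but not perfect. Tameness lets us differentiate the generic point of a stratum, and a singular point can move invisibly only if all its root valuations are divisible by $p$. Each such point may add one to the dimension of the stratum. In Section \ref{section-dimension} we show that these points together also impose at least as many linear conditions on the tangent vectors. This is the main new step. It combines Clifford's theorem for vector bundles with the partition of a root system into $h$ bases. The theorems are deduced in Section \ref{section-regularity}.

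Some ingredients are taken from elsewhere. The approximation by \textit{good} elements, by projecting along the subsystem of roots of larger valuation, follows \cite{Fintzen}; it appears in the proofs of Lemma \ref{Lemma-derivative} and Theorem \ref{Thm-nodes}. Sending a deformation of a curve to a section of a normal sheaf is the classical approach to Severi varieties (see \cite{DH}). The lattice $\Lambda(\gamma)$ below describes the tangent spaces of root valuation strata in \cite{GKM}, and iterated approximation by good elements goes back to Howe and is used in \cite{KM}.

\medskip
\textbf{Notation.} We fix an algebraically closed field $k$ of characteristic $p>0$, and we always assume $p \nmid \abs{W}$. Unless stated otherwise, $G$ is an almost simple group over $k$ and $\ft$ is the Lie algebra of a maximal torus. We regard the roots $\alpha \in \Phi$ as linear forms on $\ft$ and write $H_\alpha \in \ft$ for the coroots. The quotient $\chi:\ft \to \fc=\ft/W$ is given by homogeneous polynomials of degrees $d_1,\dots,d_r$. We have $2\leq d_i \leq h$, $\prod d_i=\abs{W}$ and $\sum d_i=r+\abs{\Phi}/2$. In particular $p>h$ implies $p \nmid \abs{W}$. The discriminant $\Delta=\prod_{\alpha \in \Phi}\alpha$ is a function on $\fc$, and $\chi$ is a $W$-torsor over $\{\Delta \neq 0\}$; see \cite[\S1]{Ngo10}.

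The curve $X$ is smooth, projective and connected, with canonical bundle $K_X$, and $L$ has degree $d>0$ with $d \geq 2g-2$. The Hitchin base is $\cA=\bigoplus_i H^0(X,L^{d_i})$, and $\cA^\heartsuit$ is the open set on which $\Delta(a) \in H^0(X,L^{\abs{\Phi}})$ is nonzero. By Riemann--Roch,
\begin{equation}\label{eqn-dim-A}
\dim \cA=r(d+1-g)+\tfrac12\abs{\Phi}d .
\end{equation}
For a geometric point $a$ of $\cA^\heartsuit$ and a point $x$ of the curve, let $w_x \in W$ generate the local monodromy of the cameral cover at $x$, and put $c_x=r-\dim \ft^{w_x}$ and $c(a)=\sum_x c_x$. The $\delta$-invariant of $a$ is
\begin{equation}\label{eqn-delta}
\delta(a)=\sum_x \tfrac12\big(\val_x\Delta(a)-c_x\big)=\tfrac12\big(\abs{\Phi}d-c(a)\big).
\end{equation}
The summands are the dimensions of the affine Springer fibers, see \cite{Bez} and \cite[\S\S3.7, 3.8, 4.9]{Ngo10}. For $Z \subset \cA^\heartsuit$ closed and irreducible, $\delta(Z)$ is the value of $\delta$ at the geometric generic point of $Z$.

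\section{Good elements and their derivatives}\label{section-good}

In this section $\kappa$ is a separably closed field containing $k$, and $a \in \fc(\kappa[[z]])$ satisfies $\Delta(a) \neq 0$. We normalize valuations by $\val(z)=1$. The valuation of a vector is the least valuation of its coordinates in a $k$-basis. The first lemma is the analogue of \cite[Proposition~2.1]{Fintzen}. It will be important that the field $\kappa$ does not have to be enlarged.

\begin{Lemma}\label{Lemma-tame}
Let $\gamma$ be a point of $\ft$ over a separable closure of $\kappa((z))$ with $\chi(\gamma)=a$. Then the field generated by $\gamma$ is $\kappa((z^{1/e}))$ for some $e$ prime to $p$, and $\val(\gamma) \geq 0$.
\end{Lemma}
\begin{proof}
The extension is Galois and its group embeds into $W$, so its degree $e$ is prime to $p$. The residue extension is purely inseparable of degree dividing $e$, hence trivial. Thus the extension is totally and tamely ramified, and it is generated by an $e$-th root of a uniformizer. Every unit of $\kappa[[z]]$ is an $e$-th power by Hensel's lemma, which gives the first claim. The second holds because $\chi$ is finite.
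\end{proof}

We fix $\gamma$ and identify the Galois group with a cyclic subgroup $\langle w \rangle$ of $W$, in such a way that $\gamma$ lies in the space of invariants for the diagonal action,
\[ V=\big(\ft \otimes_k \kappa((z^{1/e}))\big)^{w}. \]
This is the Lie algebra of a tame torus. Its Moy--Prasad filtration is given by $V_s=\{v \mid \val(v) \geq s\}$ and $V_{s+}=\{v \mid \val(v)>s\}$. We put $c=r-\dim \ft^w$.

\begin{Lemma}\label{Lemma-basis}
There are a basis $v_1,\dots,v_r$ of $\ft$ and rational numbers $0 \leq \nu_i<1$ with $\sum \nu_i=c/2$ such that the vectors $v_iz^{-\nu_i}$ form a $\kappa[[z]]$-basis of $V_{(-1)+}$. The dual vectors $v_i^*z^{\nu_i}$ form a basis of $(\ft^* \otimes \kappa[[z^{1/e}]])^w$.
\end{Lemma}
\begin{proof}
Take eigenvectors $v_i$ of $w$, and let $\nu_i \in [0,1)\cap\frac1e\bZ$ be the number for which $v_iz^{-\nu_i}$ is invariant. Both claims about bases are then immediate. The characteristic polynomial of $w$ is the reduction of a product of cyclotomic polynomials, so the eigenvalues are stable under inversion. Hence the $c$ nonzero $\nu_i$ are stable under $\nu \mapsto 1-\nu$, and their sum is $c/2$.
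\end{proof}

For $\Psi \subset \Phi$, let $\ft_\Psi$ be the span of the $H_\alpha$ with $\alpha \in \Psi$, and let $\fz_\Psi$ be the common kernel of $\Psi$. The next lemma is the splitting used in the proof of \cite[Theorem~3.3]{Fintzen}.

\begin{Lemma}\label{Lemma-splitting}
Suppose $\Psi$ is stable under the reflections in its own elements. Then $\ft=\ft_\Psi \oplus \fz_\Psi$, and $\Psi$ spans the dual of $\ft_\Psi$. Moreover $\ft_\Phi=\ft$, and every $\bZ$-basis of $\bZ\Phi$ is a basis of $\ft^*$.
\end{Lemma}
\begin{proof}
The set $\Psi$ is a root system. The determinant of its Cartan matrix divides the order of its Weyl group (\cite[VI.2, Proposition~7]{Bourbaki}), which divides $\abs{W}$. So the Cartan matrix is invertible over $k$, and all claims follow.
\end{proof}

\begin{Def}
The \textit{depths} of $\gamma$ are the distinct values $0 \leq s_1<\dots<s_m$ taken by $\val\alpha(\gamma)$ for $\alpha \in \Phi$. We call $a$ \textit{inseparable} if $\val\Delta(a)>0$ and all depths lie in $p\bZ_{(p)}$. We define a lattice in $V_0$ by
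\[ \Lambda(\gamma)=\{v \in V \mid \val\alpha(v) \geq \val\alpha(\gamma) \text{ for all } \alpha \in \Phi\}. \]
\end{Def}

Put $\Phi_0=\Phi$ and $\Phi_j=\{\alpha \mid \val\alpha(\gamma)>s_j\}$ for $1 \leq j \leq m$. Following Adler, we say that a nonzero element of valuation $s$ is \textit{good of depth $s$} for a set of roots if each of these roots either vanishes on it or takes a value of valuation $s$.

\begin{Prop}\label{Prop-good}
There is a decomposition $\ft=\ft^1 \oplus \dots \oplus \ft^m$ into nonzero $w$-stable $k$-subspaces, with $\ft^m=\ft_{\Phi_{m-1}}$, that has the following properties. Let $V=\bigoplus V^j$ and $\gamma=\sum \gamma_j$ be the induced decompositions.
\begin{enumerate}[label=(\arabic*)]
\item $\Lambda(\gamma)=\bigoplus_j V^j_{s_j}$.
\item The element $\gamma_j$ is good of depth $s_j$ for $\Phi_{j-1}$.
\end{enumerate}
\end{Prop}
\begin{proof}
Each $\Phi_j$ is stable under its own reflections by the ultrametric inequality, and under $w$ because $\gamma \in V$. Put $\ft^j=\ft_{\Phi_{j-1}} \cap \fz_{\Phi_j}$. By Lemma \ref{Lemma-splitting} we have $\ft_{\Phi_{j-1}}=\ft^j \oplus \ft_{\Phi_j}$. Since $\Phi_m$ is empty, $\ft=\bigoplus \ft^j$.

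Let $v=\sum v_j \in V$. The roots in $\Phi_{j-1}$ vanish on $\ft^i$ for $i<j$, and they span the dual of $\bigoplus_{i \geq j}\ft^i$. Therefore
\[ \min_{\alpha \in \Phi_{j-1}} \val\alpha(v)=\min_{i \geq j}\val(v_i). \]
The vector $v$ lies in $\Lambda(\gamma)$ if and only if the left side is at least $s_j$ for all $j$. As the $s_j$ increase, this is equivalent to $\val(v_j) \geq s_j$ for all $j$, which proves (1).

In particular $\val(\gamma_j) \geq s_j$. The roots in $\Phi_j$ vanish on $\gamma_j$. For $\alpha$ in the nonempty set $\Phi_{j-1}-\Phi_j$, the value $\alpha(\gamma_j)=\alpha(\gamma)-\sum_{i>j}\alpha(\gamma_i)$ has valuation exactly $s_j$. This proves (2) and shows that $\ft^j \neq 0$.
\end{proof}

We write $\gamma'=d\gamma/dz$. If $\partial$ is a $k$-derivation of $\kappa$, then $\gamma^\partial$ denotes the series obtained by applying $\partial$ to each coefficient of $\gamma$. Both are elements of $V$.

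\begin{Lemma}\label{Lemma-derivative}\leavevmode
\begin{enumerate}[label=(\arabic*)]
\item We have $\gamma^\partial \in \Lambda(\gamma)$ and $\gamma' \in V_{(-1)+}$.
\item If $\val\Delta(a)>0$ and $a$ is not inseparable, then $\gamma' \notin \Lambda(\gamma)$.
\item If $a$ is inseparable, then $\val\Delta(a) \geq p$. If in addition $c=0$, then $\val\Delta(a) \geq 2p$.
\end{enumerate}
\end{Lemma}
\begin{proof}
The subspaces $\ft^j$ are defined over $k$, so both derivatives can be computed on each $\gamma_j$ separately. We have $\val(\gamma_j^\partial) \geq s_j$, and differentiating in $z$ kills the constant term. This gives (1). If $s_j \notin p\bZ_{(p)}$, then $s_j$ has nonzero image in $k$, so $\val(\gamma_j')=s_j-1$. Now (2) follows from Proposition \ref{Prop-good}(1).

In (3), the number $\val\Delta(a)=\sum_\alpha \val\alpha(\gamma)$ is a positive integer in $p\bZ_{(p)}$. If $c=0$, then $\gamma \in \ft(\kappa[[z]])$, so each $\val\alpha(\gamma)$ is an integer multiple of $p$. The roots $\alpha$ and $-\alpha$ contribute equally.
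\end{proof}

\section{Bounds for the dimension of a stratum}\label{section-dimension}

Let $\Omega$ be an algebraically closed extension of $k$ and $a \in \cA^\heartsuit(\Omega)$. We denote the base change of $X$ to $\Omega$ again by $X$. Choose a solution $\gamma$ of $\chi(\gamma)=a$ over a separable closure of $\Omega(X)$, and let $\pi:Y \to X$ be the smooth projective curve whose function field it generates. Then $\pi$ is Galois with group $\Gamma \subset W$, and $\gamma$ is a $\Gamma$-invariant section of $\ft \otimes \pi^*L$. The \textit{anisotropic locus} of $\cA^\heartsuit$ is the set on which $\ft^\Gamma=0$.

The space $(\ft \otimes \Omega(Y))^\Gamma$ has dimension $r$ over $\Omega(X)$. After choosing a point of $Y$ above $x \in X$ and a trivialization of $L$ near $x$, its completion at $x$ becomes the space $V$ of Section \ref{section-good}. The lattices $V_{(-1)+}$ and $\Lambda(\gamma)$ in this completion do not depend on the choices. Let $\Sigma$ be the finite set of points at which $a$ is inseparable. We define two vector bundles $\cE \subset \cN$ on $X$ with generic fiber $(\ft \otimes \Omega(Y))^\Gamma$ by giving their completed stalks:
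\[ \cN_x=V_{(-1)+} \ \text{ for all } x, \qquad
\cE_x=\begin{cases}\Lambda(\gamma) & \text{if } x \in \Sigma,\\ \cN_x & \text{if } x \notin \Sigma.\end{cases} \]

\begin{Lemma}\label{Lemma-N}
The Euler characteristic of $\cN \otimes L$ is
\begin{equation}\label{eqn-euler}
r(d+1-g)+\tfrac12 c(a)=\dim\cA-\delta(a).
\end{equation}
We have $H^1(X,\cN \otimes M)=0$ for every line bundle $M$ of degree greater than $2g-2$, and $h^1(\cN \otimes K_X)=\dim \ft^\Gamma$.
\end{Lemma}
\begin{proof}
A generator of $\bigwedge^r \ft^*$ defines a rational section of $\pi^*\det\cN^{-1}$. By Lemma \ref{Lemma-basis} it has valuation $-c_x/2$ at the points above $x$. Hence $\deg\cN=c(a)/2$, and \eqref{eqn-euler} follows from \eqref{eqn-dim-A} and \eqref{eqn-delta}. The same lemma gives $\cN^\vee=(\ft^* \otimes \pi_*\cO_Y)^\Gamma$. Thus $H^1(X,\cN \otimes M)$ is dual to $\big(\ft^* \otimes H^0(Y,\pi^*(K_X \otimes M^{-1}))\big)^\Gamma$. This space vanishes if $\deg M>2g-2$. For $M=K_X$ it has dimension $\dim\ft^\Gamma$, because $p \nmid \abs{\Gamma}$.
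\end{proof}

The following proposition replaces generic smoothness.

\begin{Prop}\label{Prop-tangent}
Let $Z \subset \cA^\heartsuit$ be closed and irreducible, let $\Omega$ be an algebraic closure of $k(Z)$, and let $a \in Z(\Omega)$ be the generic point. Then
\[ \dim Z \leq \abs{\Sigma}+h^0(\cE \otimes L). \]
If $\Sigma$ is empty and equality holds, then at every zero $x$ of $\Delta(a)$ the image of $H^0(X,\cN \otimes L)$ in $\cN_x$ is contained in $\Lambda(\gamma)+\Omega\gamma'$, for a suitable local coordinate and trivialization of $L$.
\end{Prop}
\begin{proof}
Let $x_1,\dots,x_n \in X(\Omega)$ be the zeros of $\Delta(a)$. For each $i$ choose, \textit{over $k$}, an open subset of the curve containing the image of $x_i$, an \'etale function $u_i$ on it, and a trivialization of $L$ on it. Put $\xi_i=u_i(x_i) \in \Omega$. Let $\kappa$ be the separable closure in $\Omega$ of $k(Z)(\xi_1,\dots,\xi_n)$. The points $x_i$ are $\kappa$-rational, since the $u_i$ are \'etale. Let $\cD$ be the space of $k$-derivations of $\kappa$. As $k$ is perfect and $\kappa$ is separable algebraic over a finite extension of $k(Z)$, we have $\dim_\kappa \cD=\dim Z$.

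Let $F$ be the field generated by $\gamma$ over $\kappa(X)$. It is a separable extension of the separably closed field $\kappa$, hence a regular one. So $F \otimes_\kappa \Omega=\Omega(Y)$, and $F/\kappa(X)$ has Galois group $\Gamma$. Each $\partial \in \cD$ extends uniquely to a derivation of $F$ that vanishes on $k(X)$, and by uniqueness this extension commutes with $\Gamma$. Since $\ft$ and $L$ are defined over $k$, we obtain a rational section $\partial\gamma$ of $\cN \otimes L$, which depends $\kappa$-linearly on $\partial$. It is regular away from the $x_i$, because derivations extend to \'etale covers.

Consider the point $x_i$ with the uniformizer $z=u_i-\xi_i$. By Lemma \ref{Lemma-tame}, a place of $F$ above $x_i$ gives an embedding $F \subset \kappa((z^{1/e}))$. The derivation $f \mapsto f^\partial-\partial(\xi_i)f'$ of $\kappa((z^{1/e}))$ restricts to $\partial$ on $\kappa$ and kills $u_i=z+\xi_i$. Since $F$ is separable algebraic over $\kappa(u_i)$, it agrees with $\partial$ on $F$. Hence at $x_i$ we have
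\begin{equation}\label{eqn-derivative}
\partial\gamma=\gamma^\partial-\partial(\xi_i)\,\gamma'.
\end{equation}

Let $\cD_0 \subset \cD$ be the subspace defined by $\partial(\xi_i)=0$ for all $x_i \in \Sigma$. Its codimension is at most $\abs{\Sigma}$. By \eqref{eqn-derivative} and Lemma \ref{Lemma-derivative}(1), we have $\partial\gamma \in H^0(X,\cE \otimes L)$ for all $\partial \in \cD_0$.

Suppose that $\partial \in \cD_0$ and $\partial\gamma=0$. Then $\partial$ kills $a=\chi(\gamma)$, so it vanishes on $k(Z)$. For $x_i \notin \Sigma$, equation \eqref{eqn-derivative} gives $\partial(\xi_i)\gamma' \in \Lambda(\gamma)$, and so $\partial(\xi_i)=0$ by Lemma \ref{Lemma-derivative}(2). Thus $\partial$ vanishes on $k(Z)(\xi_1,\dots,\xi_n)$, and therefore $\partial=0$. Because $F \otimes_\kappa \Omega=\Omega(Y)$, the resulting map $\cD_0 \otimes_\kappa \Omega \to H^0(X,\cE \otimes L)$ is injective as well. This proves the inequality.

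If $\Sigma$ is empty and equality holds, then the sections $\partial\gamma$ span $H^0(X,\cN \otimes L)$. The last claim then follows from \eqref{eqn-derivative}.
\end{proof}

It remains to show that passing from $\cN$ to $\cE$ removes enough sections. The conditions imposed at the points of $\Sigma$ need not be independent, so we estimate the degrees of all subsheaves of $\cE$ instead. We return to an arbitrary $a \in \cA^\heartsuit(\Omega)$ and put
\[ c^\circ=\sum_{x \notin \Sigma}c_x, \qquad \tau=\frac1h\sum_{x \in \Sigma}\val_x\Delta(a). \]

\begin{Lemma}\label{Lemma-degree}
Every subsheaf $\cS \subset \cE$ of rank $\rho \geq 0$ satisfies
\[ \deg\cS \leq \tfrac12c^\circ \qquad\text{and}\qquad \deg\cS+\rho d \leq \tfrac12c^\circ+rd-\tau . \]
\end{Lemma}
\begin{proof}
For $\alpha \in \Phi$, let $m(\alpha)$ be the number of zeros of $\alpha(\gamma) \in H^0(Y,\pi^*L)$ above $\Sigma$, counted with multiplicity and divided by $\abs{\Gamma}$. Since $\alpha(\gamma) \neq 0$, we have $0 \leq m(\alpha) \leq d$. Moreover $\sum_\alpha m(\alpha)=h\tau$.

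Let $\alpha_1,\dots,\alpha_r$ be simple roots with reflections $\sigma_1,\dots,\sigma_r$. The group generated by the Coxeter element $\sigma_1\cdots\sigma_r$ has order $h$ and acts freely on $\Phi$, and the roots $\sigma_r\cdots\sigma_{i+1}(\alpha_i)$ for $1 \leq i \leq r$ represent its orbits (\cite[VI.1, Proposition~33]{Bourbaki}). These representatives are obtained from the simple roots by a unitriangular matrix, so they form a $\bZ$-basis of $\bZ\Phi$. By Lemma \ref{Lemma-splitting}, it follows that $\Phi$ is a disjoint union of $h$ bases of $\ft^*$. One of these bases, say $B$, satisfies $\sum_{\alpha \in B}m(\alpha) \geq \tau$.

The generic fiber of $\pi^*\cS$ is a $\rho$-dimensional subspace of $\ft \otimes \Omega(Y)$. Choose $\beta_1,\dots,\beta_\rho \in B$ whose restrictions to this subspace are linearly independent. Then $\beta_1 \wedge \dots \wedge \beta_\rho$ is a nonzero rational section of $\pi^*\det\cS^{-1}$. At a point above $x \notin \Sigma$ it has valuation at least $-c_x/2$, by Lemma \ref{Lemma-basis}. At a point above $x \in \Sigma$ it has valuation at least $\sum_i \val\beta_i(\gamma)$, by the definition of $\Lambda(\gamma)$. Taking the degree of its divisor and dividing by $\abs{\Gamma}$, we find
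\[ -\deg\cS \geq -\tfrac12c^\circ+\sum_{i=1}^\rho m(\beta_i). \]
The last sum is nonnegative. It is also at least $\tau-(r-\rho)d$, since each of the other $r-\rho$ elements of $B$ has $m(\alpha) \leq d$. These two bounds give the two inequalities.
\end{proof}

We also need Xiao's version of Clifford's theorem, see \cite[Theorem~2.1]{BGN}. We recall the proof to make clear that it is valid in characteristic $p$.

\begin{Lemma}\label{Lemma-Clifford}
Let $Q$ be a semistable bundle on $X$ of rank $\rho$ and slope $\mu$. Then $h^0(Q)=0$ if $\mu<0$, and $h^0(Q)=\rho(\mu+1-g)$ if $\mu>2g-2$. If $0 \leq \mu \leq 2g-2$, then $h^0(Q) \leq \rho(1+\mu/2)$.
\end{Lemma}
\begin{proof}
The first two claims follow from semistability, Serre duality and Riemann--Roch. For the third we may assume $h^0(Q)>0$, and by Riemann--Roch also $h^1(Q)>0$. For $\rho=1$ the claim is Clifford's theorem, and we use induction on $\rho$.

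Let $Q_1$ be a proper nonzero subbundle of maximal slope, and put $Q_2=Q/Q_1$. Both are semistable, and $\mu(Q_1) \leq \mu \leq \mu(Q_2)$. A nonzero section of $Q$ shows that $\mu(Q_1) \geq 0$. The kernel of a nonzero map $Q \to K_X$ has slope at most $\mu(Q_1)$, so $\deg Q \leq (\rho-1)\mu(Q_1)+2g-2$. Therefore
\[ \deg Q_2 \leq (\rk Q_2-1)\mu(Q_1)+2g-2 \leq (2g-2)\rk Q_2. \]
The induction hypothesis applies to $Q_1$ and $Q_2$, and we add the two bounds.
\end{proof}

\begin{Prop}\label{Prop-sections}
Put $\theta=\max(\frac12,1-\frac gd)$ and $\varepsilon=\max(0,g-\frac d2)$. Then
\[ h^0(\cE \otimes L) \leq r(d+1-g)+r\varepsilon+\tfrac12c^\circ-\theta\tau . \]
\end{Prop}
\begin{proof}
We first claim that a semistable bundle $Q$ of slope $\mu \geq 0$ satisfies
\begin{equation}\label{eqn-chord}
h^0(Q) \leq \rk(Q)\big(1+\theta\mu+(1-\theta)\max(\mu-d,0)\big).
\end{equation}
For $\mu \leq 2g-2$ this follows from Lemma \ref{Lemma-Clifford} and $\frac12 \leq \theta \leq 1$. For $\mu>2g-2$ it is equivalent to $(1-\theta)\min(\mu,d) \leq g$, which holds because $1-\theta \leq g/d$.

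Let $\cE'' \subset \cE' \subset \cE$ be the steps of the Harder--Narasimhan filtration that collect the slopes $\geq 0$ and $\geq -d$, respectively. The bundle $(\cE/\cE') \otimes L$ has no sections. Summing \eqref{eqn-chord} over the semistable subquotients of $\cE' \otimes L$ gives
\[ h^0(\cE \otimes L) \leq \rk\cE'+\theta(\deg\cE'+d\rk\cE')+(1-\theta)\deg\cE''. \]
We apply the second inequality of Lemma \ref{Lemma-degree} to $\cE'$ and the first to $\cE''$. This bounds the right side by $r+\theta rd+\frac12c^\circ-\theta\tau$. Finally, $\theta d=d-g+\varepsilon$.
\end{proof}

\section{Conditions for $\delta$-regularity}\label{section-regularity}

We can now compare the dimension gained at the inseparable points with the number of conditions that they impose.

\begin{Thm}\label{Thm-main}
Let $G$ be almost simple, suppose $p \nmid \abs{W}$, and let $Z \subset \cA^\heartsuit$ be closed and irreducible.
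\begin{enumerate}[label=(\arabic*)]
\item If $d \geq 2g$ and $2p(d-g) \geq hd$, then $\codim Z \geq \delta(Z)$. In particular, this holds if $d \geq 2g$ and $p>h$.
\item If $d=2g-1$ and $p>(2r-1)h$, then $\codim Z \geq \delta(Z)$.
\item If $L=K_X$ and $p>(2r-1)h$, then $\codim Z \geq \delta(Z)-\dim\ft^\Gamma$, where $\Gamma$ is the monodromy group at the generic point of $Z$. In particular, $\codim Z \geq \delta(Z)$ if this point is anisotropic.
\end{enumerate}
\end{Thm}
\begin{proof}
Let $a$ be the geometric generic point of $Z$. If $\Sigma$ is empty, then $\cE=\cN$, and all three statements follow from Proposition \ref{Prop-tangent} and Lemma \ref{Lemma-N}. So assume that $\Sigma$ is nonempty.

Put $\eta=\theta p/h-\frac12$. In each of the three cases $\eta \geq 0$. We claim that every $x \in \Sigma$ satisfies
\[ \frac{c_x}{2}+\frac{\theta}{h}\val_x\Delta(a) \geq 1+\eta . \]
Indeed, by Lemma \ref{Lemma-derivative}(3) the left side is at least $\frac12+\theta p/h=1+\eta$ if $c_x \geq 1$, and it is at least $2\theta p/h=1+2\eta$ if $c_x=0$. Summing over $\Sigma$ gives
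\[ \tfrac12\big(c(a)-c^\circ\big)+\theta\tau \geq (1+\eta)\abs{\Sigma}. \]
Together with Propositions \ref{Prop-tangent} and \ref{Prop-sections} and equation \eqref{eqn-euler}, this yields
\begin{equation}\label{eqn-final}
\codim Z \geq \delta(Z)+\eta\abs{\Sigma}-r\varepsilon .
\end{equation}
In case (1) we have $\varepsilon=0$, and we are done. In cases (2) and (3) we have $\varepsilon \leq 1$, $\theta=\frac12$ and $\eta>r-1$. Hence $\codim Z>\delta(Z)-1$, and both $\codim Z$ and $\delta(Z)$ are integers.
\end{proof}

The correction term in (3) is needed. For $G=\SL_2$, the squares of sections of $K_X$ form a set of codimension $2g-3$ on which $\delta=2g-2$.

Part (1) also applies to primes below $h$. Table \ref{table-primes} lists the data needed to see which ones.

\begin{table}[h]\centering\footnotesize
\begin{tabular}{|c|c|c|c|c|c|c|c|c|}
\hline type & $A_n$ & $B_n,C_n\ (n\geq2)$ & $D_n\ (n \geq 4)$ & $E_6$ & $E_7$ & $E_8$ & $F_4$ & $G_2$\\
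\hline $h$ & $n+1$ & $2n$ & $2n-2$ & 12 & 18 & 30 & 12 & 6\\
\hline $p \nmid \abs{W}$ & $p>n+1$ & $p>n$ & $p>n$ & $p\geq7$ & $p\geq11$ & $p\geq11$ & $p\geq5$ & $p\geq5$\\
\hline
\end{tabular}
\caption{Coxeter numbers and primes not dividing the order of the Weyl group}\label{table-primes}
\end{table}

\begin{Cor}\label{Cor-all-primes}
Suppose that $p \nmid \abs{W}$, and exclude $p=5$ for $F_4$ and $p=11,13$ for $E_8$. If $d \geq (1+h/2)g$, then $\codim Z \geq \delta(Z)$ for all closed irreducible $Z \subset \cA^\heartsuit$.
\end{Cor}
\begin{proof}
We have $d \geq 2g$ and $1-g/d \geq h/(h+2)$. Table \ref{table-primes} shows that $2p \geq h+2$. Hence Theorem \ref{Thm-main}(1) applies.
\end{proof}

\begin{Rem}
We do not know whether the inequality holds for all $p \nmid \abs{W}$ and all $d>2g-2$. The three excluded pairs are those with $2p<h$, and Proposition \ref{Prop-tangent} is too weak for them. To see this, take $g=0$ and $L=M^p$, and let $a$ be the Frobenius image of a generic point of the Hitchin base for $M$. Then $\abs{\Sigma}=c(a)=rhd/p$, which exceeds \eqref{eqn-euler} for large $d$. This locus does not itself violate the inequality.
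\end{Rem}

\begin{Rem}
Theorem \ref{Thm-main} also holds for the outer form of $G$ defined by a connected \'etale Galois cover $X' \to X$ with group $\Theta$ acting faithfully on the Dynkin diagram. Since $\abs{\Theta}$ is prime to $p$, the basic invariants can be chosen to span a $\Theta$-stable space. Then $\cA$ is the space of $\Theta$-invariants in the Hitchin base of $X'$, and \eqref{eqn-dim-A} remains true. One takes for $Y$ the curve generated by $\gamma$ over $X'$, so that $\Gamma \subset W \rtimes \Theta$. The inertia groups still lie in $W$, and the derivations in Proposition \ref{Prop-tangent} vanish on $k(X')$. No other change is needed in the proofs.
\end{Rem}

The decomposition into good elements also determines what happens in the case of equality.

\begin{Thm}\label{Thm-nodes}
Let $G$ be almost simple with $p \nmid \abs{W}$. Suppose that $d>2g$ and $2p(d-g)>hd$; the second condition follows from the first if $p>h$. Let $Z \subset \cA^\heartsuit$ be closed and irreducible with $\codim Z=\delta(Z)$, and let $a$ be its geometric generic point. Then $\Delta(a)$ has exactly $\delta(Z)$ double zeros, and its other zeros are simple. At each point of $Y$ above a zero, exactly one pair of roots $\pm\alpha$ vanishes on $\gamma$.
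\end{Thm}
\begin{proof}
Here $\varepsilon=0$ and $\eta>0$, so $\Sigma$ is empty by \eqref{eqn-final}. By Lemma \ref{Lemma-N}, equality holds in Proposition \ref{Prop-tangent}.

Let $x$ be a zero of $\Delta(a)$. Since $d-2>2g-2$, Lemma \ref{Lemma-N} shows that $H^0(X,\cN \otimes L)$ surjects onto $\cN_x/z^2\cN_x=V_{(-1)+}/V_{1+}$. Hence $V_{(-1)+}=\Lambda(\gamma)+\Omega\gamma'+V_{1+}$ by Proposition \ref{Prop-tangent}. Using Proposition \ref{Prop-good}, we obtain
\begin{equation}\label{eqn-count}
\sum_{j=1}^m \dim_\Omega V^j_{(-1)+}\big/\big(V^j_{s_j}+V^j_{1+}\big) \leq 1 .
\end{equation}
The $j$-th term is at least $\dim\ft^j$ if $s_j>0$, and it equals $2\dim\ft^j$ if $s_j>1$. If $s_j=0$, it is the number of eigenvalues of $w_x$ on $\ft^j$ that differ from $1$.

Since $\Delta(a)$ vanishes at $x$, we have $s_m>0$. Thus \eqref{eqn-count} forces $s_m$ to be the only positive depth, with $s_m \leq 1$ and $\dim\ft^m=1$, and it forces $w_x$ to act trivially on $\ft^j$ for $j<m$. It follows that $\Phi_{m-1}=\{\pm\alpha\}$, that $\val_x\Delta(a)=2s_m$, and that $w_x$ acts on $\ft^m$ by a sign. If the sign is $-1$, then $s_m=\frac12$ and $c_x=1$. If it is $+1$, then $s_m=1$ and $c_x=0$. The contribution of $x$ to \eqref{eqn-delta} is $0$ in the first case and $1$ in the second.
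\end{proof}

The case of a reductive group follows from the almost simple one.

\begin{Cor}\label{Cor-reductive}
Let $G$ be connected reductive with $p \nmid \abs{W}$. Each part of Theorem \ref{Thm-main} holds for $G$ if its hypotheses hold for every almost simple factor of $G$. In part (3), one replaces $\ft$ by the span of the coroots.

In particular, let $G=\GL_n$, $p>n$ and $d \geq 2g$. Then the reduced spectral curves with $\delta$-invariant $\delta$ form a set of codimension at least $\delta$ in $\cA$. If $d>2g$, the generic member of any component of codimension exactly $\delta$ has $\delta$ ordinary nodes and no other singularities.
\end{Cor}
\begin{proof}
The argument of Lemma \ref{Lemma-splitting} decomposes $\ft$ into a central part and the Cartan subalgebras of the almost simple factors. Accordingly $\cA=\cA_0 \times \prod_i\cA_i$, where $\cA_0$ comes from the center, and $\delta$ is the sum of the invariants of the factors. Let $Z_i$ be the closure of the image of $Z$ in $\cA_i^\heartsuit$. Then $\codim Z \geq \sum_i \codim Z_i$ and $\delta(Z)=\sum_i\delta(Z_i)$, and the correction terms in (3) add up in the same way. This proves the first claim.

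For $\GL_n$ we have $h=n$. The normalized spectral curve is tamely ramified over $X$, so the discriminant formula identifies \eqref{eqn-delta} with the usual $\delta$-invariant of the spectral curve. In the situation of Theorem \ref{Thm-nodes}, a simple zero of $\Delta(a)$ is a smooth ramification point. At a double zero, two unramified eigenvalues differ by a series of valuation one, which gives an ordinary node.
\end{proof}

Finally, we place ourselves in the setting of \cite{Ngo10}. Thus $k$ is the algebraic closure of a finite field, $G$ is semisimple, $p>2h$ for every factor of $G$, and $L$ is the square of a line bundle and has degree greater than $2g$. Let $f$ be the Hitchin fibration over the anisotropic locus, after the \'etale base change made there. The \textit{stable part} of the perverse cohomology of $Rf_*\overline{\mathbb{Q}}_\ell$ is the summand on which the component group of the Picard stack acts trivially.

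\begin{Cor}\label{Cor-support}
Every simple constituent of the stable part of the perverse cohomology of $Rf_*\overline{\mathbb{Q}}_\ell$ has full support.
\end{Cor}
\begin{proof}
Let $Z$ be the support of such a constituent. Ng\^o proves, without any assumption of $\delta$-regularity, that $\codim Z \leq \delta(Z)$, and that equality forces $Z$ to be the whole base (\cite[\S\S7.2, 7.8]{Ngo10}). Codimension and $\delta$ are unchanged by \'etale base change, so Corollary \ref{Cor-reductive} gives the opposite inequality.
\end{proof}

\begin{thebibliography}{dCFFM25}
\small
\bibitem[Bez96]{Bez} R. Bezrukavnikov, \textit{The dimension of the fixed point set on affine flag manifolds}, Math. Res. Lett. \textbf{3} (1996), 185--189.
\bibitem[Bou02]{Bourbaki} N. Bourbaki, \textit{Lie groups and Lie algebras. Chapters 4--6}, Springer, 2002.
\bibitem[BGN97]{BGN} L. Brambila-Paz, I. Grzegorczyk and P. E. Newstead, \textit{Geography of Brill--Noether loci for small slopes}, J. Algebraic Geom. \textbf{6} (1997), 645--669.
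\bibitem[CHT23]{CHT} K. Christ, X. He and I. Tyomkin, \textit{On the Severi problem in arbitrary characteristic}, Publ. Math. IH\'ES \textbf{137} (2023), 1--45.
\bibitem[CL16]{CL} P.-H. Chaudouard and G. Laumon, \textit{Un th\'eor\`eme du support pour la fibration de Hitchin}, Ann. Inst. Fourier \textbf{66} (2016), 711--727.
\bibitem[dC17]{dC} M. A. de Cataldo, \textit{A support theorem for the Hitchin fibration: the case of $\SL_n$}, Compos. Math. \textbf{153} (2017), 1316--1347.
\bibitem[dCFFM25]{dCFFM} M. A. de Cataldo, R. Fringuelli, A. Fernandez Herrero and M. Mauri, \textit{Hitchin fibrations are Ng\^o fibrations}, preprint, 2025.
\bibitem[DH88]{DH} S. Diaz and J. Harris, \textit{Ideals associated to deformations of singular plane curves}, Trans. Amer. Math. Soc. \textbf{309} (1988), 433--468.
\bibitem[Fin21]{Fintzen} J. Fintzen, \textit{Tame tori in $p$-adic groups and good semisimple elements}, Int. Math. Res. Not. (2021), no.~19, 14882--14904.
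\bibitem[GKM09]{GKM} M. Goresky, R. Kottwitz and R. MacPherson, \textit{Codimensions of root valuation strata}, Pure Appl. Math. Q. \textbf{5} (2009), 1253--1310.
\bibitem[HL26]{HL} T. Hameister and S. Leslie, \textit{Relative Hitchin fibrations and endoscopy for unitary Friedberg--Jacquet varieties}, arXiv:2610.30366.
\bibitem[KM03]{KM} J.-L. Kim and F. Murnaghan, \textit{Character expansions and unrefined minimal $K$-types}, Amer. J. Math. \textbf{125} (2003), 1199--1234.
\bibitem[Ng\^o10]{Ngo10} B. C. Ng\^o, \textit{Le lemme fondamental pour les alg\`ebres de Lie}, Publ. Math. IH\'ES \textbf{111} (2010), 1--169.
\bibitem[Ng\^o11]{Ngo11} B. C. Ng\^o, \textit{Decomposition theorem and abelian fibration}, in: On the stabilization of the trace formula, International Press, 2011, 253--264.
\bibitem[Tyo13]{Tyomkin} I. Tyomkin, \textit{On Zariski's theorem in positive characteristic}, J. Eur. Math. Soc. \textbf{15} (2013), 1783--1803.
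\end{thebibliography}

\end{document}
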